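\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{romantheorem}{Theorem}
\renewcommand{\theromantheorem}{\Roman{romantheorem}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
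\newcommand{\fh}{\mathfrak h}
\newcommand{\fe}{\mathfrak e}
\newcommand{\bS}{\mathbf S}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\diag}{diag}

\title{Counting adjoint orbits and counting representations of arithmetic lattices of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An arithmetic lattice $\Gamma$ in characteristic zero with the congruence subgroup property has $N^{\alpha(\Gamma)+o(1)}$ irreducible representations of dimension at most $N$. It is known that $1/15\leq\alpha(\Gamma)\leq 2$. We prove that $\alpha(\Gamma)$ tends to $1/4$ as the absolute rank of $\Gamma$ tends to infinity. For example, $\alpha(\SL_n(\Z))\to 1/4$. The same limit holds for compact open subgroups of split $p$-adic groups. The main step is a convergence theorem for an integral over a complex simple Lie algebra, which we prove by restricting to random Levi subalgebras.
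\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Main results}

For a group $\Gamma$, let $R_N(\Gamma)$ be the number of isomorphism classes of irreducible complex representations of $\Gamma$ of dimension at most $N$. If $\Gamma$ is profinite, only continuous representations are counted. The degree of representation growth of $\Gamma$ is
\[
\alpha(\Gamma)=\limsup_{N\to\infty}\frac{\log R_N(\Gamma)}{\log N}.
\]
For arithmetic lattices of high rank, Larsen and Lubotzky \cite{LL} showed that $\alpha$ stays away from zero, and Aizenbud and Avni \cite{AA18} showed that it stays bounded. Our first result is that it converges.

By an \emph{arithmetic lattice} we mean an infinite group commensurable with $G(O_{k,T})$, where $O_{k,T}$ is a ring of $T$-integers in a number field $k$ and $G$ is a connected, simply connected, absolutely almost simple $k$-group. Its \emph{absolute rank} is the rank of $G$ over $\C$. It has the \emph{congruence subgroup property} if the congruence kernel of $G(O_{k,T})$ is finite.

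Throughout the introduction, $A$ and $r_0$ are sufficiently large absolute constants.

\begin{introtheorem}[See \S\S\ref{ssec:arith}]\label{thm:A}
If $\Gamma$ is an arithmetic lattice of absolute rank $r\geq r_0$ with the congruence subgroup property, then
\[
\frac14-\frac1{2r}\ \leq\ \alpha(\Gamma)\ \leq\ \frac14+Ar^{-1/11}.
\]
In particular,
\[
\lim_{n\to\infty}\alpha(\SL_n(\Z))=\lim_{n\to\infty}\alpha(\Symp_{2n}(\Z))=\frac14 .
\]
\end{introtheorem}

We deduce Theorem \ref{thm:A} from our second result, which says how rare small adjoint orbits over finite rings are.

\begin{introtheorem}[See \S\S\ref{ssec:local}]\label{thm:B}
Let $\fg$ be the Chevalley Lie ring of an irreducible root system of rank $r\geq r_0$, and consider the sums
\[
\sum_{X\in\fg(\Z/p^k)}\big|\,[X,\fg(\Z/p^k)]\,\big|^{-a}.
\]
\begin{enumerate}
\item If $a\geq\frac98+Ar^{-1/11}$, they are bounded independently of the prime $p$ and of $k$.
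\item If $0<a<\frac98-\frac1{4r}$, they are unbounded in $k$, for every prime $p$.
\end{enumerate}
\end{introtheorem}

\subsection{Counting representations}

The number $\alpha(\Gamma)$ is the abscissa of convergence of the representation zeta function $\zeta_\Gamma(s)=\sum_\rho(\dim\rho)^{-s}$, where $\rho$ runs over the irreducible representations. Suppose that $\Gamma$ is an arithmetic lattice with the congruence subgroup property. Then $\alpha(\Gamma)$ is finite \cite{LM} and at least $1/15$ \cite{LL}. It is rational, and the $\limsup$ defining it is a limit \cite{Avn}. Avni, Klopsch, Onn, and Voll \cite{AKOV16} proved that it equals a constant $\alpha_\Phi$ depending only on the absolute root system $\Phi$. The first two values are $\alpha_{A_1}=2$ \cite{LL} and $\alpha_{A_2}=1$ \cite{AKOV13}. The problem of finding these constants is raised in \cite[\S1]{LL} and \cite[\S1.2]{AKOV16}, and both papers note the lack of even a conjectural answer.

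The first upper bound independent of $\Phi$ was $\alpha_\Phi\leq746$, due to Aizenbud and Avni \cite{AA16,AA18}. They showed that $\alpha_\Phi\leq 2n-2$ if the variety of homomorphisms from the surface group of genus $n$ to $G$ has rational singularities. After improvements such as \cite{GH}, this property was established for $n=2$, by Budur \cite{Bud} in type $A$ and by Herbig, Schwarz, and Seaton \cite{HSS} in general. Thus $\alpha_\Phi\leq2$. This is the limit of the method, since it only sees the values of $\zeta_\Gamma$ at even integers. These correspond to integer values of $a$ in Theorem \ref{thm:B}, under the substitution $a=1+s/2$.

We also prove a local version of Theorem \ref{thm:A}. Here the known bounds are $\alpha<2$ \cite{HSS} and, for isotropic groups, $\alpha\geq1/15$ \cite{LL}.

\begin{romantheorem}[See \S\S\ref{ssec:local}]\label{thm:local}
Let $F$ be a finite extension of $\Q_p$, let $G$ be an absolutely almost simple $F$-group of absolute rank $r\geq r_0$, and let $K\subset G(F)$ be a compact open subgroup. Then $\alpha(K)<\frac14+Ar^{-1/11}$. If $G$ is split, then $\alpha(K)\geq\frac14-\frac1{2r}$.
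\end{romantheorem}

The passage to lattices requires an estimate that is uniform in $p$.

\begin{romantheorem}[See \S\S\ref{ssec:adelic}]\label{thm:adelic}
Let $G$ be a simply connected, almost simple Chevalley group scheme of rank $r\geq r_0$, and let $s\geq\frac14+Ar^{-1/11}$. There is a constant $C$ such that
\[
\zeta_{G(\Z_p)}(s)-1\leq Cp^{-2}\qquad\text{for every prime } p.
\]
\end{romantheorem}

\begin{remark*}
We do not compute $\alpha_\Phi$ for an individual $\Phi$, and we have not optimized the exponent $1/11$. In types $A$ and $C$ our lower bound is at least $1/4$; see \S\S\ref{ssec:lower}. The lower bounds come from a short computation with block matrices, in the spirit of \cite[\S8]{LL}. Almost all of the paper is devoted to the upper bounds.
\end{remark*}

\subsection{An integral over a complex Lie algebra}

\subsubsection{The result}

The sums in Theorem \ref{thm:B} are truncations of a $p$-adic integral. By resolution of singularities, it is enough to bound the analogous integral over $\C$.

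\begin{romantheorem}[See \S\ref{sec:integral}]\label{thm:integral}
Let $\fg$ be a complex simple Lie algebra of rank $r\geq r_0$, with any Hermitian inner product. If $a\geq\frac98+Ar^{-1/11}$, then
\[
\int_{\fg}\det\big(1+\ad X\,(\ad X)^*\big)^{-a}\,dX<\infty .
\]
\end{romantheorem}

\subsubsection{Sketch of the proof of Theorem \ref{thm:integral}}

Take $\fg=\mathfrak{sl}_n$ and write the integrand as $e^{-a\ell(X)}$. Weyl's integration formula replaces $X$ by $H+x$, with $H$ diagonal and $x$ strictly upper triangular. The Jacobian is at most $e^{D(H)}$, where $D(H)=\sum_{\beta>0}\log(1+|\beta(H)|^2)$. Since $\ell\geq2D$, the factor $e^{-\ell/8}$ cancels a quarter of $D$. Roughly speaking, we need to show that $\int e^{-\ell(H+x)}dx$ is at most $e^{-\frac34D(H)}$. There are three steps.
\begin{enumerate}[(a)]
\item We bound the integral by integrals over block diagonal matrices, where the blocks are random and have size about $b=n^{1/5}$. This uses only that $\ell$ is plurisubharmonic and invariant under the compact torus. The tool is Berndtsson's complex version of Pr\'ekopa's theorem.
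\item We arrange the blocks in chains. For each chain we write down a product of minors whose log canonical threshold is as close to $1$ as we wish, for suitable eigenvalues. Its degree exceeds the number of integration variables by about $\frac34\binom b2$ per block. This gives the required decay for large eigenvalues in general position.
\item The eigenvalues need not be in general position. However, the eigenvalues of a chain are a small random sample of those of $H$. We show that, on average, a translation invariant polynomial is at least as large on such a sample as the power of the discriminant of the same degree.
\end{enumerate}

Each step has earlier relatives. Step (a) is analogous to Brion's bound for the dimension of a variety with a torus action in terms of fixed loci of subtori \cite{Bri}, and one case of its proof uses a deformation argument of Berndtsson and Lempert \cite{BL}. Degeneration was applied to representation growth in \cite{AA16}, and the last degeneration in step (b) is familiar from Frobenius splitting; see \cite{Knu}. Step (c) refines the proof of the Schwartz--Zippel lemma.

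\subsection{Structure of the paper}

In \S\ref{sec:prel} we state the results from complex analysis and group theory that we use.

In \S\ref{sec:integral} we prove Theorem \ref{thm:integral}. Steps (a), (b), and (c) are carried out in \S\S\ref{ssec:levi}, \S\S\ref{ssec:chains}, and \S\S\ref{ssec:sample}. An additional estimate for the orthogonal and symplectic cases is in \S\S\ref{ssec:middle}, and the pieces are combined in \S\S\ref{ssec:pf.integral}.

In \S\ref{sec:zeta} we prove Theorems \ref{thm:B}, \ref{thm:local}, \ref{thm:adelic}, and \ref{thm:A}, in this order.

\section{Preliminaries}\label{sec:prel}

\subsection{Conventions}
\begin{itemize}
\item The rank is always larger than a suitable absolute constant. In particular, all root systems are classical.
\item Constants implied by $O(\cdot)$ in numerical estimates are absolute. The letter $C$ denotes a constant that may change from line to line. It may depend on the root system and on fixed auxiliary data, but not on the quantities $H,R,x,y,\pi,p$ that vary in an estimate.
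\item We write $g(z)=\log(1+|z|^2)$ for $z\in\C$, and we abbreviate ``plurisubharmonic'' to ``psh''.
\item $\E$ denotes expectation. If $f$ is a random function with finitely many possible values, H\"older's inequality says that
\begin{equation}\label{eq:holder}
\log\int e^{-\E f}\leq\E\log\int e^{-f}.
\end{equation}
\end{itemize}

\subsection{Heights of matrices}

For a complex matrix $T$, not necessarily square, let $\hgt(T)=\log\det(1+TT^*)$. By the Cauchy--Binet formula, $e^{\hgt(T)}$ is the sum of the squared absolute values of all minors of $T$, including the empty minor $1$. The next lemma is immediate from these two descriptions.

\begin{lemma}\label{lem:height}
$ $
\begin{enumerate}
\item The function $\hgt$ is non-negative, continuous, psh, and unitarily invariant. It does not increase when passing to a submatrix.
\item If $T$ is block triangular with square diagonal blocks $T_i$, then $\hgt(T)\geq\sum\hgt(T_i)$.
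\item If $T'$ lies in a fixed bounded set, then $\hgt(T+T')\leq\hgt(T)+C$.
\end{enumerate}
\end{lemma}

For square matrices $X,Y$, let $\ell(X,Y)$ be the height of the operator $Z\mapsto XZ-ZY$. If $X$ and $Y$ are upper triangular, the lemma gives
\begin{equation}\label{eq:crude}
\ell(X,Y)\ \geq\ \sum_j\hgt(X-Y_{jj})\ \geq\ \sum_{i,j}g(X_{ii}-Y_{jj}).
\end{equation}

\subsection{Plurisubharmonic functions}

\begin{theorem}[Berndtsson]\label{thm:ber}
Let $\phi(t,z)$ be psh on $\C^k\times\C^l$, and let $B\subset\C^l$ be either a polydisc centered at $0$ or all of $\C^l$. Suppose that there are positive integers $w_j$ such that $\phi$ is invariant under the circle action $z_j\mapsto e^{iw_j\vartheta}z_j$. Then
\[
t\longmapsto-\log\int_Be^{-\phi(t,z)}dz
\]
is psh or identically $-\infty$.
\end{theorem}

This is a special case of \cite[Theorem 1.1]{Ber}, which says that $\log K_t(z,z)$ is psh or identically $-\infty$, where $K_t$ is the Bergman kernel of $B$ with the weight $e^{-\phi(t,\cdot)}$. Indeed, the average of a holomorphic function over an orbit of the circle is its value at $0$, so $K_t(0,0)$ is the reciprocal of the integral.

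For a polynomial $f$, let $\lct(f)$ be the supremum of the numbers $\theta$ for which $|f|^{-2\theta}$ is integrable near the origin.

\begin{theorem}[{Varchenko; see \cite[Theorem 0.2]{DK}}]\label{thm:semi}
If $f_\mu\to f$ locally uniformly as $\mu\to0$ and $\lct(f)>\theta$, then $\lct(f_\mu)>\theta$ for all small $\mu$.
\end{theorem}

\begin{theorem}[{H\"ormander, Bombieri, Skoda; see \cite[\S4.4]{Hor}}]\label{thm:hor}
If $\phi$ is psh on $\C^l$ and not identically $-\infty$, there is a non-zero entire function $f$ with $\int|f|^2e^{-\phi}(1+|z|^2)^{-3l}dz<\infty$.
\end{theorem}

\subsection{The orbit method}

Let $\fu$ be a $\Z_p$-Lie lattice in a semisimple $p$-adic Lie algebra, and let $\widehat\fu$ be its Pontryagin dual. For $\lambda\in\widehat\fu$, put
\[
\rad\lambda=\{x\in\fu\mid\lambda([x,\fu])=1\},\qquad \|\lambda\|=[\fu:\rad\lambda].
\]

\begin{theorem}\label{thm:orbit}
$ $
\begin{enumerate}
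\item \emph{(\cite{How,Jai})} After replacing $\fu$ by $p^j\fu$ for a large $j$, the group $U=\exp\fu$ satisfies $\zeta_U(s)=\sum_{\lambda\in\widehat\fu}\|\lambda\|^{-1-s/2}$.
\item \emph{(\cite{GS}; see also \cite[\S4]{AKOV16})} Let $G$ be a Chevalley group scheme, let $p$ be large with respect to $G$, and let $U\subset G(\Z_p)$ be the preimage of a $p$-subgroup $\overline U\subset G(\F_p)$. Then $\fu=\log U$ is a Lie lattice, equal to the preimage of $\log\overline U$ in $\fg(\Z_p)$. The formula
\[
\chi(\exp x)=|\Omega|^{-1/2}\sum_{\lambda\in\Omega}\lambda(x)
\]
gives a bijection between the $U$-orbits $\Omega\subset\widehat\fu$ and the irreducible characters of $U$. Moreover, $|\Omega|=\|\lambda\|$ for $\lambda\in\Omega$.
\end{enumerate}
\end{theorem}

\subsection{Finite linear groups}\label{ssec:nori}

Fix a Chevalley group scheme $G$ with a faithful representation. For a subgroup $S\subset G(\F_p)$, let $S^+$ be the subgroup generated by the unipotent elements $\gamma\in S$, and let $\bS\subset G_{\F_p}$ be the algebraic group generated by the corresponding one-parameter groups $t\mapsto\exp(t\log\gamma)$. We write $R_u$ for the unipotent radical and $O_p$ for the largest normal $p$-subgroup or pro-$p$ subgroup.

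\begin{theorem}[{\cite[Theorems A, B, C]{Nor}}]\label{thm:nori}
There is a constant $C$ such that, for $p>C$ and every $S\subset G(\F_p)$, the following hold.
\begin{enumerate}
\item $S^+=\bS(\F_p)^+$, and $\bL=\bS/R_u(\bS)$ is connected and semisimple.
\item $\Lie\bS$ is spanned by the logarithms of the unipotent elements of $S$. An element of $G(\overline{\F_p})$ that normalizes $\Lie\bS$ normalizes $\bS$.
\item There is an abelian subgroup $S'\subset S$ of order prime to $p$ with $[S:S'S^+]\leq C$.
\end{enumerate}
\end{theorem}

We use the following standard facts, valid for $p$ large with respect to $G$. A connected linear group of dimension $d$ has between $(p-1)^d$ and $(p+1)^d$ points over $\F_p$. We have $O_p(S)=R_u(\bS)(\F_p)$, and the Killing form of $\Lie\bL$ is non-degenerate. If $\widetilde\bL$ is the simply connected cover of $\bL$, then $S^+/O_p(S)$ is the image of $\widetilde\bL(\F_p)$, and every projective representation of $\widetilde\bL(\F_p)$ lifts to a linear one. We also need three results on characters.

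\begin{theorem}\label{thm:finite}
Let $\bL$ be a simply connected semisimple $\F_p$-group of fixed type and of rank $r$, with $p$ large.
\begin{enumerate}
\item \emph{(\cite{FG})} $\bL(\F_p)$ has at most $Cp^r$ irreducible representations.
\item \emph{(\cite[Theorem 1.1]{LS05})} If $\bL$ is absolutely almost simple with Coxeter number $h$ and $s>2/h$, then $\zeta_{\bL(\F_p)}(s)\to1$ as $p\to\infty$.
\item \emph{(\cite{LS74})} If $\bL$ is split and almost simple, every non-trivial irreducible representation of $\bL(\F_p)$ has dimension at least $(p^r-1)/2$.
\end{enumerate}
\end{theorem}

\section{The complex integral}\label{sec:integral}
\setcounter{theorem}{0}

In this section, $\fg$ is one of $\mathfrak{sl}_n$, $\mathfrak{so}_{2n+1}$, $\mathfrak{sp}_{2n}$, $\mathfrak{so}_{2n}$ over $\C$, and $V$ is its natural module. The bilinear forms are antidiagonal with entries $\pm1$. A change of the inner product multiplies the integrand of Theorem \ref{thm:integral} by a bounded factor, so we use the Hilbert--Schmidt norm $|X|$. Put $\ell(X)=\hgt(\ad X)$.

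Let $\ft$ and $\fn$ be the subalgebras of diagonal and of strictly upper triangular matrices, and let $W$ be the Weyl group. Denote the first $n$ diagonal entries by $e_n,\ldots,e_1$, so that every positive root has one of the forms $e_j\pm e_i$ with $i<j$, $e_j$, or $2e_j$. On each root space we use a matrix entry as a coordinate. If $\fv$ is a sum of root spaces, $\fv(R)$ denotes the polydisc of radius $R$ in $\fv$. For $H\in\ft$, let
\[
D(H)=\sum_{\beta>0}g(\beta(H)),
\]
where $\beta$ runs over the positive roots. Theorem \ref{thm:integral} will follow quickly from the next estimate.

\begin{theorem}\label{thm:fiber}
There is an absolute constant $A_0$ with the following property. Let $n$ be large, $\eps=n^{-1/11}$, and $a=\frac98+A_0\eps$. Then, for all regular $H\in\ft$ and all $R\geq1$,
\[
F_R(H):=\int_{\{x\in\fn\,\mid\,|H+x|\leq R\}}e^{-a\ell(H+x)}dx\ \leq\ CR^{\eps}e^{-(1+\eps)D(H)}.
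\]
\end{theorem}

\subsection{Restriction to a random Levi subalgebra}\label{ssec:levi}

Fix $m\geq1$. The set of \emph{colors} is $\{1,\ldots,m\}$ in type $A$ and $\{-m,\ldots,m\}$ in the other types. Let $M$ be the number of colors. Let $\kappa=(\kappa_1,\ldots,\kappa_n)$ be a sequence of independent, uniformly distributed colors. We regard $\kappa$ as a cocharacter of the adjoint torus, with $e_j(\kappa)=\kappa_j$. Let $\fn_\kappa\subset\fn$ be the sum of the root spaces of the positive roots that vanish on $\kappa$.

\begin{proposition}\label{prop:levi}
Let $\phi$ be a continuous psh function on $\fn$ that is invariant under the compact torus. Then
\[
\log\int_{\fn(R)}e^{-\phi}\ \leq\ M\cdot\E\log\int_{\fn_\kappa(R)}e^{-\phi/M}.
\]
\end{proposition}

\begin{proof}
Let $\fv_j$ be the sum of the root spaces of the roots $e_j\pm e_i$ $(i<j)$, $e_j$, and $2e_j$, and put $\fv_{\leq j}=\fv_1\oplus\cdots\oplus\fv_j$. Define functions $\phi_j$ on $\fv_{\leq j}$ and $\psi_j^\kappa$ on $\fv_{\leq j}\cap\fn_\kappa$ by $\phi_n=\phi$, $\psi^\kappa_n=\phi|_{\fn_\kappa}$, and
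\[
e^{-\phi_{j-1}(x)}=\int_{\fv_j(R)}e^{-\phi_j(x+v)}dv,\qquad
e^{-\psi^\kappa_{j-1}(x)/M}=\int_{(\fv_j\cap\fn_\kappa)(R)}e^{-\psi^\kappa_j(x+v)/M}dv.
\]
The $\phi_j$ are continuous and invariant under the compact torus. The $j$-th coordinate circle of this torus fixes $\fv_{\leq j-1}$ and has positive weights on $\fv_j$. By Theorem \ref{thm:ber} and descending induction, all the $\phi_j$ are psh.

The space $\fv_{\leq j}\cap\fn_\kappa$ depends only on $\kappa_1,\ldots,\kappa_j$. We prove by descending induction that
\begin{equation}\label{eq:levi.ind}
\phi_j(x)\geq\E\big[\psi_j^\kappa(x)\mid\kappa_1,\ldots,\kappa_j\big]\qquad\text{for }x\in\fv_{\leq j}\cap\fn_\kappa .
\end{equation}
For $j=n$ this is an equality, and for $j=0$ it is the proposition.

Fix $\kappa_1,\ldots,\kappa_{j-1}$ and $x\in\fv_{\leq j-1}\cap\fn_\kappa$. Each root occurring in $\fv_j$ vanishes on $\kappa$ for exactly one value $c$ of $\kappa_j$. This gives a decomposition $\fv_j=\bigoplus_c\fv_{j,c}$, and we write $v=\sum v_c$ accordingly. We claim that
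\begin{equation}\label{eq:levi.step}
\int_{\fv_j(R)}e^{-\phi_j(x+v)}dv\ \leq\ \prod_c\int_{\fv_{j,c}(R)}e^{-\phi_j(x+v_c)/M}dv_c .
\end{equation}

Let $c\neq0$. Define a cocharacter $\xi$ by $\xi_j=1$, by $\xi_i=\pm1$ if $i<j$ and $\kappa_i=\pm c$, and by $\xi_i=0$ otherwise. It fixes $x$ and $\fv_{j,c}$, and it has positive weights on $\fv_{j,c'}$ for all $c'\neq c$. Thus $t\mapsto\phi_j(\xi(t)(x+v))$ extends to a radial subharmonic function on $\C$. Such a function is smallest at $0$, so
\[
\phi_j(x+v)\geq\phi_j(x+v_c)\qquad(c\neq0).
\]
In type $A$, averaging over $c$ proves \eqref{eq:levi.step}. In the other types, consider
\[
f(t)=-\log\int_{\fv_j(R)}\exp\Big(-\frac1M\sum_{c\neq0}\phi_j(x+v_c)-\frac1M\,\phi_j\Big(x+v_0+t\sum_{c\neq0}v_c\Big)\Big)dv .
\]
By Theorem \ref{thm:ber}, applied to the $j$-th circle, $f$ is subharmonic on $\C$. For $c\neq0$ this circle has weight one on $\fv_{j,c}$, so $\phi_j(x+v_c)$ is unchanged when $v_c$ is multiplied by a scalar of modulus one. A change of variables now shows that $f$ is radial. Hence $f(1)\geq f(0)$. The left side of \eqref{eq:levi.step} is at most $e^{-f(1)}$ and the right side is $e^{-f(0)}$, which proves the claim.

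Using \eqref{eq:levi.step}, then \eqref{eq:levi.ind} for $j$, and then \eqref{eq:holder}, we get
\[
\phi_{j-1}(x)\geq-\sum_c\log\int_{\fv_{j,c}(R)}e^{-\phi_j(x+v_c)/M}dv_c
\geq\frac1M\sum_c\E\big[\psi^\kappa_{j-1}(x)\mid\kappa_1,\ldots,\kappa_{j-1},\kappa_j=c\big].
\]
This is \eqref{eq:levi.ind} for $j-1$.
\end{proof}

\subsection{Chains of triangular matrices}\label{ssec:chains}

For a square matrix $X$, let $\Delta_j(X)$ be the minor formed by the first $j$ rows and the last $j$ columns.

\begin{lemma}\label{lem:minor}
Let $X,Y$ be upper triangular matrices of indeterminates, of sizes $b,b'\geq2k$. The operator $Z\mapsto XZ-ZY$ has a minor $\mathcal D(X,Y)$ of size $bb'-\binom{k+1}2$ such that
\[
\lim_{\mu\to0}\mu^{-\binom{k+1}2}\,\mathcal D(X,\mu Y)=\pm(\det X)^{b'-2k}\prod_{j=1}^k\Delta_{b-j}(X^2)\,\Delta_j(Y).
\]
\end{lemma}

\begin{proof}
After reversing the order of the columns of $Z$, the operator has the matrix $T=X\otimes1-1\otimes Y'$, where $Y'$ is the reflection of $Y$ in the antidiagonal. Note that $\Delta_j(Y')=\Delta_j(Y)$. Let
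\[
\Sigma=\{(i,j)\mid i,j\geq1,\ i+j\leq k+1\},\qquad \Sigma^*=\{(b+1-i,\,b'+1-j)\mid(i,j)\in\Sigma\},
\]
and let $\mathcal D$ be the minor of $T$ obtained by deleting the rows $\Sigma^*$ and the columns $\Sigma$. Jacobi's formula for the minors of an inverse gives $\mathcal D=\pm\det T\cdot\det(T^{-1})_{\Sigma,\Sigma^*}$. When $Y$ is replaced by $\mu Y$,
\[
T^{-1}=X^{-1}\otimes1+\mu\,X^{-2}\otimes Y'+\cdots .
\]
Since $b'\geq2k$, the first term has no non-zero entries in $\Sigma\times\Sigma^*$. So the limit in the lemma is $\pm(\det X)^{b'}\det(X^{-2}\otimes Y')_{\Sigma,\Sigma^*}$.

For $k\times k$ matrices $E,E'$, the minor $\det(E\otimes E')_{\Sigma,\Sigma}$ is the product of all leading principal minors of $E$ and of $E'$. This is clear if $E,E'$ are upper triangular. Since $\Sigma$ is closed under decreasing a coordinate, neither side changes when $E,E'$ are multiplied on the left by lower unitriangular matrices. So the identity holds on a dense set, and hence always. Apply it to the upper right $k\times k$ corners of $X^{-2}$ and $Y'$, with the columns reversed. We obtain
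\[
\det(X^{-2}\otimes Y')_{\Sigma,\Sigma^*}=\pm\prod_{j=1}^k\Delta_j(X^{-2})\Delta_j(Y).
\]
Finally, $\Delta_j(X^{-2})=\pm(\det X)^{-2}\Delta_{b-j}(X^2)$, again by Jacobi's formula.
\end{proof}

Fix integers $L\geq2$, $k\geq1$, and $b_1,\ldots,b_L>2k$. A \emph{chain} consists of upper triangular matrices $X_1,\ldots,X_L$ of these sizes, together with a number $y_0\in\C$. Let $y\in\C^N$, where $N=1+\sum b_i$, be the list consisting of $y_0$ and all diagonal entries. Let $x$ be the list of all entries above the diagonals.

Let $J_i$ be the set obtained from $\{1,\ldots,b_i-1\}$ by removing its first $k$ elements if $i>1$, and removing its last $k$ elements if $i<L$. Put
\begin{align*}
P(y,x)&=\prod_{i=1}^{L-1}\mathcal D(X_i,X_{i+1})\cdot\prod_{i=1}^L\prod_{j\in J_i}\Delta_j(X_i-y_0),\\
\Lambda(y,x)&=\sum_{i=1}^{L-1}\ell(X_i,X_{i+1})+\sum_{i=1}^L|J_i|\hgt(X_i-y_0).
\end{align*}
Then $e^\Lambda\geq\max(1,|P|^2)$. The polynomial $P$ is homogeneous, and it is unchanged when a multiple of $\mathbf 1=(1,\ldots,1)$ is added to $y$.

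\begin{lemma}\label{lem:lct}
$ $
\begin{enumerate}
\item For every $\theta<1$, there is $y\notin\C\mathbf1$ such that $\lct P(y,\cdot)>\theta$.
\item Let $t\cdot x$ be obtained from $x$ by multiplying the entries on the $d$-th superdiagonals by $t^d$, and let $t^\omega$ be the determinant of this linear map. Then $P(y,t\cdot x)=t^\omega P(y,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We degenerate $P$ three times.

First, set $y_0=0$ and replace $X_i$ by $\mu^iX_i$. By Lemma \ref{lem:minor}, after division by a power of $\mu$, the polynomial $P$ tends to
\[
P_0=\pm\prod_{i=1}^{L-1}(\det X_i)^{b_{i+1}-2k}\cdot\prod_{i=1}^L\prod_{j=1}^{b_i-1}\Delta_j(X_i^{\,n_{ij}}),\qquad n_{ij}\in\{1,2\}.
\]
The sets $J_i$ were chosen so that each pair $(i,j)$ occurs exactly once.

Second, for each $X=X_i$, of size $b=b_i$, fix the diagonal to be $E=\diag(\mu^{-1},\ldots,\mu^{-b})$ and write $X=UE$, with $U$ unitriangular. Then $X^2=U\cdot EUE^{-1}\cdot E^2$, and $EUE^{-1}\to1$ as $\mu\to0$. Thus, after multiplication by powers of $\mu$, both $\Delta_j(X)$ and $\Delta_j(X^2)$ tend to $\Delta_j(U)$.

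Third, multiply the $d$-th superdiagonal of $U$ by $\mu^{d^2}$. The term of $\Delta_j(U)$ given by a bijection $\sigma$ from rows to columns is multiplied by $\mu^{\sum(\sigma(l)-l)^2}$. By strict convexity, the increasing bijection is the only one minimizing the exponent. So $\Delta_j(U)$ degenerates to the product of the entries on the $(b-j)$-th superdiagonal.

The final limit is the product of all the variables, whose log canonical threshold is $1$. For $\mu\neq0$, each step amounts to a choice of diagonal entries, an invertible linear change of $x$, and multiplication by a non-zero constant. Applying Theorem \ref{thm:semi} to the three steps in reverse order proves the first claim.

The map $x\mapsto t\cdot x$ is conjugation by diagonal matrices, so it multiplies every factor of $P$ by a power of $t$. The total exponent can be read off from $P_0$. It is $\sum_{i,j}j(b_i-j)=\omega$.
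\end{proof}

\begin{definition}
A psh function $u\not\equiv-\infty$ on $\C^N$ is \emph{admissible of degree $\gamma$} if
\[
u(ty+z\mathbf1)=u(y)+\gamma\log|t|^2\qquad(t\in\C^\times,\ z\in\C).
\]
We put $u^*(y)=\sup\{u(y+\xi)\mid|\xi_1|,\ldots,|\xi_N|\leq1\}$, and we write $\|y\|$ for the distance from $y$ to the line $\C\mathbf1$.
\end{definition}

\begin{proposition}\label{prop:chain}
For every $\eta>0$ there is an admissible function $u$, of degree
\[
\gamma\ \geq\ \sum_{i=1}^{L-1}\Big(b_ib_{i+1}-\binom{k+1}2\Big)-\sum_{i=1}^L\binom{b_i}2-1,
\]
with the following property. If $R\geq1$ and all entries of $y$ have modulus at most $R$, then the integral of $e^{-\Lambda(y,x)}$ over the polydisc of radius $R$ in $x$ is at most $CR^{2\eta}e^{-u^*(y)}$.
\end{proposition}

\begin{proof}
Choose $0<\theta<1$ with $(1-\theta)\omega<\eta$ and $(1-\theta)\deg P\leq1$. Define
\[
u(y)=-\log\int|P(y,x)|^{-2\theta}\big(\|y\|^2+|x|^2\big)^{-\eta}dx,
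\]
where the integral is over all $x$. By Lemma \ref{lem:lct}(2), the integrand is invariant under $x\mapsto t\cdot x$ for $|t|=1$. By Theorem \ref{thm:ber}, $u$ is psh or identically $-\infty$.

Take $y$ as in Lemma \ref{lem:lct}(1). Then $|P(y,\cdot)|^{-2\theta}$ is integrable on some ball $B$ around $0$. For $t\geq1$, its integral over $t\cdot B$ is $t^{2(1-\theta)\omega}$ times its integral over $B$, and $t\cdot B$ contains the ordinary dilate $tB$. Summing over dyadic shells gives $u(y)>-\infty$. By homogeneity, $u$ is admissible of degree $\theta\deg P+\eta-\sum\binom{b_i}2$, which satisfies the stated bound.

If all $|\xi_i|\leq1$, then Lemma \ref{lem:height}(3) gives
\[
e^{-\Lambda(y,x)}\leq Ce^{-\Lambda(y+\xi,x)}\leq C|P(y+\xi,x)|^{-2\theta}.
\]
On the polydisc we have $\|y+\xi\|^2+|x|^2\leq CR^2$. So the integral is at most $CR^{2\eta}e^{-u(y+\xi)}$, and we take the infimum over $\xi$.
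\end{proof}

\subsection{Admissible functions at random points}\label{ssec:sample}

In this subsection, $N\geq2$ and $\pi$ is a finitely supported probability measure on $\C$. Its energy is
\[
I(\pi)=\iint g(z-z')\,d\pi(z)d\pi(z').
\]
We first decompose $\pi$ into equilibrium measures.

\begin{lemma}\label{lem:equilibrium}
One can write $\pi$ as a convex combination $\sum_jp_j\sigma_j$ of probability measures, and find numbers $\nu_1\geq\nu_2\geq\cdots$, such that
\begin{enumerate}
\item $\int g(z-z_0)\,d\sigma_j(z)\geq\nu_j-\log4$ for all $j$ and all $z_0\in\C$.
\item $I(\pi)\leq\sum_{j,j'}p_jp_{j'}\max(\nu_j,\nu_{j'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inductively, let $K_j$ be the support of $\pi_j=\pi-\sum_{i<j}p_i\sigma_i$. Let $\sigma_j$ maximize $I$ among the probability measures on $K_j$, let $\nu_j=I(\sigma_j)$, and let $p_j$ be the largest number with $p_j\sigma_j\leq\pi_j$. The sets $K_j$ decrease strictly, so the process ends and the $\nu_j$ are non-increasing.

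By maximality, the potential $\int g(z-z_0)d\sigma_j(z)$ is at most $\nu_j$ for $z_0\in K_j$, and therefore equals $\nu_j$ on the support of $\sigma_j$. For $j'\geq j$, the measure $\sigma_{j'}$ is supported on $K_j$, which gives (2). For (1), let $z_1$ be a point of the support of $\sigma_j$ nearest to $z_0$. Every $z$ in this support satisfies $|z-z_1|\leq2|z-z_0|$, so $g(z-z_0)\geq g(z-z_1)-\log4$.
\end{proof}

\begin{proposition}\label{prop:SZ}
Let $Q\neq0$ be a homogeneous polynomial of degree $d$ on $\C^N$ that is invariant under translation by $\C\mathbf1$. Let $y$ have the law $\pi^{\otimes N}$, and let $\xi$ be an independent uniform point of the torus $|\xi_1|=\cdots=|\xi_N|=1$. Then
\[
\E\log|Q(y+\xi)|^2\geq d\cdot I(\pi)-C,
\]
where $C$ depends only on $Q$.
\end{proposition}

\begin{proof}
For an ordering $\tau$ of the variables, let $Q_0=Q$, and let $Q_t$ be the leading coefficient of $Q_{t-1}$ with respect to $y_{\tau(t)}$. This is a non-zero, homogeneous, translation invariant polynomial in the remaining $N-t$ variables. Denote its degree by $d_t$; thus $d_N=0$. We claim that, for uniformly random $\tau$,
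\begin{equation}\label{eq:degrees}
\E\,d_t\leq d\binom{N-t}2\Big/\binom N2 .
\end{equation}
Let $\delta_i$ be the degree of $Q$ in $y_i$. The polynomials of degree at most $\delta_i$ in each $y_i$ form a finite-dimensional $\mathfrak{sl}_2$-module with raising operator $\sum\partial/\partial y_i$. In this module, $Q$ is a highest weight vector of weight $\sum\delta_i-2d$. Hence $\sum\delta_i\geq2d$. The same argument applies to $Q_t$, and gives $\E\,d_{t+1}\leq\big(1-\frac2{N-t}\big)\E\,d_t$ for $t\leq N-2$. This implies \eqref{eq:degrees}.

Decompose $\pi$ as in Lemma \ref{lem:equilibrium}. To sample $y$, first choose independent indices $j_1,\ldots,j_N$ with the law $(p_j)$, and then choose $y_i$ with the law $\sigma_{j_i}$. Condition on the indices. For every $z_0\in\C$, Jensen's formula gives
\[
\E\log|y_i+\xi_i-z_0|^2=\E\log\max(1,|y_i-z_0|^2)\geq\nu_{j_i}-\log8 .
\]
Factor $Q$ as a polynomial in $y_{\tau(1)}$ and integrate in that variable. Then do the same for $Q_1$, and so on. For every ordering $\tau$, we obtain
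\begin{equation}\label{eq:lex}
\E\big[\log|Q(y+\xi)|^2\mid j_1,\ldots,j_N\big]\ \geq\ \sum_{t=1}^N(d_{t-1}-d_t)\,\nu_{(t)}-C,\qquad \nu_{(t)}=\nu_{j_{\tau(t)}} .
\end{equation}

Choose $\tau$ so that $j_{\tau(1)}\leq\cdots\leq j_{\tau(N)}$, breaking ties at random. Then $\nu_{(1)}\geq\cdots\geq\nu_{(N)}$. By symmetry, $\tau$ is uniformly distributed and independent of this sequence. The sum in \eqref{eq:lex} equals $d\,\nu_{(1)}-\sum_{t=1}^{N-1}d_t(\nu_{(t)}-\nu_{(t+1)})$. By \eqref{eq:degrees}, its expectation is at least
\[
d\binom N2^{-1}\E\sum_{t=1}^N(N-t)\,\nu_{(t)}=d\binom N2^{-1}\E\sum_{i<i'}\max(\nu_{j_i},\nu_{j_{i'}})\ \geq\ d\cdot I(\pi).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:admissible}
If $u$ is admissible of degree $\gamma$, then $\int u^*d\pi^{\otimes N}\geq(\gamma-1)I(\pi)-C$, where $C$ depends only on $u$.
\end{corollary}

\begin{proof}
Let $l=4N^2$. Apply Theorem \ref{thm:hor} to the function $lu$ on $\C^N/\C\mathbf1$. The weight is invariant under scalars of modulus one, so we may replace the resulting entire function by one of its non-zero homogeneous components. This gives a homogeneous, translation invariant polynomial $Q\neq0$ with
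\[
\int_{\C^N/\C\mathbf1}|Q|^2e^{-lu}(1+\|y\|^2)^{-3N}dy<\infty .
\]
Convergence at the origin, in polar coordinates, forces $\deg Q\geq l\gamma-N$. Now restrict the integral to the unit ball around a point $y$. All norms on the space of polynomials of degree at most $\deg Q$ are equivalent, so
\[
\log|Q(y+\xi)|^2\leq l\,u^*(y)+3N\log(1+\|y\|^2)+C\qquad\text{if all }|\xi_i|\leq1 .
\]
We also have
\begin{equation}\label{eq:norm}
\log(1+\|y\|^2)\leq\sum_{i=2}^Ng(y_i-y_1).
\end{equation}
Proposition \ref{prop:SZ} therefore gives $l\int u^*d\pi^{\otimes N}\geq(l\gamma-N-3N^2)I(\pi)-C$.
\end{proof}

We need a version for sampling without replacement. For $H\in\ft$, let $\pi_H$ be the law of $e_j(H)$ in type $A$, and the law of $\pm e_j(H)$ in the other types. Here $j$ and the sign are uniformly random. In the second case, the inequality $\max|z\pm z'|\geq|z|$ gives
\begin{equation}\label{eq:short}
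\int g(2z)\,d\pi_H(z)\leq\int g\,d\pi_H+\log4\leq2I(\pi_H)+\log4 .
\end{equation}

\begin{corollary}\label{cor:sample}
Suppose that $N^3\leq n/2$. Let $w\in W$ be uniformly random, and let $y_1,\ldots,y_N$ be the numbers $e_j(wH)$ for $N$ fixed distinct indices $j$. Outside type $A$, we allow these to be multiplied by fixed signs. Then, for every admissible $u$ of degree $\gamma\geq2$,
\[
\E\,u^*(y)\geq\Big(\gamma-1-\frac{\gamma N^3}n\Big)I(\pi_H)-C,\qquad
\E\,g(y_1-y_2)\geq\Big(1-\frac8n\Big)I(\pi_H)-C .
\]
\end{corollary}

\begin{proof}
Write $I=I(\pi_H)$. Sample $z$ from $\pi_H^{\otimes N}$ by choosing independent indices $j_1,\ldots,j_N$ and signs. Let $\mathcal B$ be the event that two of the indices coincide. The law of $y$ is the law of $z$ conditioned on the complement of $\mathcal B$. This is true also in type $D$, because $N<n$.

For $l\neq l'$ and $i\neq1$, we have $\E[1_{j_l=j_{l'}}\,g(z_i-z_1)]\leq(I+1)/n$. Indeed, if $\{l,l'\}\neq\{1,i\}$, the two factors are independent. Otherwise the expectation is zero in type $A$, and is $\frac1{2n}\int g(2z)d\pi_H$ in the other types, where \eqref{eq:short} applies.

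By homogeneity, $u^*(z)\leq\gamma\log(1+\|z\|^2)+C$. Together with \eqref{eq:norm}, this gives $\E[1_{\mathcal B}\,u^*(z)]\leq\gamma N^3I/n+C$. Subtract this from Corollary \ref{cor:admissible} and divide by the probability of the complement of $\mathcal B$. The coefficient of $I$ is non-negative, so the first inequality follows. The second is proved in the same way, with $N=2$, starting from $\E\,g(z_1-z_2)=I$.
\end{proof}

\subsection{The block of color zero}\label{ssec:middle}

Outside type $A$, the Levi subalgebra has one orthogonal or symplectic factor. For this factor, a rough bound is enough.

\begin{lemma}\label{lem:middle}
Let $\fn_0$ be the algebra of strictly upper triangular matrices in $\mathfrak{so}_d$ or $\mathfrak{sp}_d$, and let $s>d$. Then $\int_{\fn_0}e^{-s\hgt(E+x)}dx$ is bounded as $E$ runs over all diagonal $d\times d$ matrices.
\end{lemma}

\begin{proof}
We use induction on $d$; the cases $d\leq1$ are trivial. Write
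\[
E+x=\begin{pmatrix}*&v'&z\\0&T&v\\0&0&*\end{pmatrix}.
\]
Here $v\in\C^{d-2}$ is arbitrary and determines $v'$. The entry $z$ is zero in the orthogonal case and arbitrary in the symplectic case. Let $(T\,|\,v)$ be the matrix $T$ with the column $v$ appended.

In the symplectic case, every minor is an affine function of $z$, so $e^{\hgt(E+x)}=c_1|z-z_0|^2+c_2$. We have $c_1\geq1$ because $z$ is a minor, and $c_2\geq e^{\hgt(T\,|\,v)}$ because the minors of $(T\,|\,v)$ do not involve $z$. So the integral over $z$ is at most $Ce^{-(s-1)\hgt(T\,|\,v)}$. In the orthogonal case, the integrand itself satisfies this bound. Next,
\[
e^{\hgt(T\,|\,v)}=e^{\hgt(T)}\big(1+|(1+TT^*)^{-1/2}v|^2\big).
\]
Since $s-1>d-2$, a linear change of $v$ gives $\int e^{-(s-1)\hgt(T\,|\,v)}dv=Ce^{-(s-2)\hgt(T)}$. The induction hypothesis applies to $T$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:fiber} and \ref{thm:integral}}\label{ssec:pf.integral}

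Let $f\geq0$ be a function on $\fg$ that is invariant under the maximal compact subgroup. By the Iwasawa decomposition, $\int_\fn f(H+x)dx$ is a normalized orbital integral, so it is a $W$-invariant function of the regular element $H$. Weyl's integration formula takes the form
\begin{equation}\label{eq:weyl}
\int_\fg f=C\int_\ft\prod_{\beta>0}|\beta(H)|^2\int_\fn f(H+x)\,dx\,dH .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:fiber}]
We may assume that $|H|\leq R$. For now, let $a$ be any number in $[\frac98,2]$. Write $I=I(\pi_H)$.

\medskip\noindent\emph{Step 1: the parameters.}
Let $L=\lceil1/\eps\rceil$, let $m$ be a multiple of $L$ between $n^{4/5}$ and $2n^{4/5}$, and let $b=n/m$. Let $k$ be the largest integer with $2k<(1-\eps)b$. For large $n$,
\begin{equation}\label{eq:parameters}
\eps^2b\geq\tfrac12n^{1/55},\qquad (2Lb)^3/n=O(n^{-7/55})\leq\eps .
\end{equation}
Choose $\kappa$ as in \S\S\ref{ssec:levi} and, independently, a uniformly random $w\in W$. Since $F_R$ is $W$-invariant, Proposition \ref{prop:levi} gives
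\begin{equation}\label{eq:start}
\log F_R(H)\leq M\cdot\E_\kappa\,\Theta(\kappa),\qquad \Theta(\kappa)=\E_w\log\int_{\fn_\kappa(R)}e^{-\frac aM\ell(wH+x)}dx .
\end{equation}

Let $V_c\subset V$ be the weight space of $\kappa$ of weight $c$. Call $\kappa$ \emph{balanced} if $|\dim V_c-b|\leq\eps b$ for all colors $c$. For $c\neq0$, the dimension of $V_c$ is a binomial random variable. The dimension of $V_0$ is twice a binomial variable, plus one in type $B$. All the means are $b+O(1)$. By Chernoff's bound and \eqref{eq:parameters}, $\kappa$ is balanced with probability at least $1-n^{-10}$. For unbalanced $\kappa$, we use the trivial bound
\begin{equation}\label{eq:unbalanced}
\Theta(\kappa)\leq2n^2\log R+C .
\end{equation}
In Steps 2--4, we fix a balanced $\kappa$.

\medskip\noindent\emph{Step 2: splitting the integrand.}
An element $X\in wH+\fn_\kappa$ acts on each $V_c$ by an upper triangular matrix $X_c$. Outside type $A$, $X_{-c}$ is minus the adjoint of $X_c$. The polydisc $\fn_\kappa(R)$ is the product of the polydiscs of the blocks $X_1,\ldots,X_m$, and of $X_0$ if it is present. In this description any $X_c$ may be replaced by $X_{-c}$.

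For $c\neq\pm c'$, the space $\Hom(V_{c'},V_c)$ embeds in $\fg$ as an $\ad X$-invariant subspace, isometrically up to a scalar. These subspaces are mutually orthogonal, except that $(c,c')$ and $(-c',-c)$ give the same one. Let $\bar\ell$ be the average of $\ell(X_c,X_{c'})$ over the ordered pairs of non-zero colors with $c\neq\pm c'$. By Lemma \ref{lem:height}, $\ell(X)$ is at least $m(m-1)\bar\ell$ in type $A$, and at least $2m(m-1)\bar\ell+\sum_{c\neq0}\ell(X_0,X_c)$ in the other types. In both cases, the coefficient of $\bar\ell$ is at least $M(m-2)$. Since $2a\leq\eps m$,
\begin{equation}\label{eq:split}
\frac aM\,\ell(X)\ \geq\ \frac aM\sum_{c\neq0}\ell(X_0,X_c)\ +\ (a-1-7\eps)\,m\bar\ell\ +\ (1+6\eps)\,m\bar\ell .
\end{equation}
The first term is absent in type $A$. We use it to integrate over $X_0$. We bound the second term below by a function of $wH$ alone, and we use the third to integrate over the remaining blocks.

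\medskip\noindent\emph{Step 3: the first two terms.}
By \eqref{eq:crude}, the first term is at least $s$ times an average of functions of the form $\hgt(X_0-z)$, where
\[
s=\frac aM\sum_{c\neq0}\dim V_c\ \geq\ \frac98\cdot\frac{2m}{2m+1}(1-\eps)b\ >\ \dim V_0 .
\]
By \eqref{eq:holder} and Lemma \ref{lem:middle}, the integral over $X_0$ is at most $C$.

By \eqref{eq:crude}, $\ell(X_c,X_{c'})$ is at least a sum of $(1-\eps)^2b^2$ or more terms $g(z-z')$, where $z,z'$ are diagonal entries of the two blocks. By Corollary \ref{cor:sample}, the second term of \eqref{eq:split} therefore contributes to $\Theta(\kappa)$ at most
\begin{equation}\label{eq:second}
-\big(a-1-O(\eps)\big)\,mb^2I+C .
\end{equation}

\medskip\noindent\emph{Step 4: the third term.}
Order the colors $1,\ldots,m$ uniformly at random. Outside type $A$, also give them independent random signs. Cut the resulting sequence of blocks into $m/L$ consecutive pieces of length $L$. Make each piece into a chain by taking $y_0$ to be the entry at a random diagonal position in the first block of the next piece, in cyclic order. We call all these choices an \emph{arrangement}. They are made independently of $w$.

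In each chain, $|J_i|\leq3\eps b$ for $1<i<L$, and $|J_1|,|J_L|\leq b$. For any two distinct places in the sequence, the expected value of $\ell$ on the corresponding pair of blocks is $\bar\ell$. By \eqref{eq:crude}, the expected value of each $\hgt(X_i-y_0)$ is at most $\bar\ell/((1-\eps)b)$. Averaging over the arrangements, with $X$ fixed, gives
\[
\E\sum_{\text{chains}}\Lambda\ \leq\ \frac mL\Big(L+\frac{3\eps L+2}{1-\eps}\Big)\bar\ell\ \leq\ (1+6\eps)\,m\bar\ell .
\]
By \eqref{eq:holder}, it is enough to bound $\E_w\log\int\exp(-\sum\Lambda)$ for each fixed arrangement. This integral is a product over the chains.

Apply Proposition \ref{prop:chain} to one chain, with $\eta=n^{-10}$. All its blocks have size $(1+O(\eps))b$, and $k=(\frac12+O(\eps))b$. Also $1/L\leq\eps$. So we get an admissible function $u$ of degree
\[
\gamma\ \geq\ \Big(1-\frac18-\frac12-O(\eps)\Big)Lb^2=\Big(\frac38-O(\eps)\Big)Lb^2 .
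\]
The list $y$ of the chain consists, up to fixed signs, of $N\leq2Lb$ coordinates of $wH$ with distinct indices. By Corollary \ref{cor:sample} and \eqref{eq:parameters},
\[
\E_w\,u^*(y)\geq\Big(\frac38-O(\eps)\Big)Lb^2I-C .
\]
For a given $n$ there are only finitely many possible lists of block sizes, so $C$ is uniform. Summing over the $m/L$ chains, the third term of \eqref{eq:split} contributes to $\Theta(\kappa)$ at most
\begin{equation}\label{eq:third}
-\Big(\frac38-O(\eps)\Big)mb^2I+2mn^{-10}\log R+C .
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
Substituting \eqref{eq:unbalanced}, \eqref{eq:second}, and \eqref{eq:third} in \eqref{eq:start} gives
\[
\log F_R(H)\leq-\Big(a-\frac58-O(\eps)\Big)Mmb^2I+\eps\log R+C .
\]
In type $A$, we have $Mmb^2=n^2$ and $2D(H)=n^2I$. In the other types, $Mmb^2\geq2n^2$. There the roots $e_j\pm e_i$ contribute at most $n^2I$ to $D(H)$, and by \eqref{eq:short} the remaining roots contribute at most $2nI+C$. In all cases, $2D(H)\leq(1+\frac2n)Mmb^2I+C$. Hence
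\[
\log F_R(H)\leq-\Big(2a-\frac54-O(\eps)\Big)D(H)+\eps\log R+C .
\]
The implied constant does not depend on $a$. For $a=\frac98+A_0\eps$ we have $2a-\frac54=1+2A_0\eps$, and the theorem follows once $A_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Keep $\eps$ and $a$ as in Theorem \ref{thm:fiber}. The $W$-orbit of $e_2-e_1$ contains at least $\binom n2$ positive roots and a basis $\beta_1,\ldots,\beta_r$ of $\ft^*$. Thus $\E_w\sum_ig(\beta_i(wH))\leq\frac4nD(H)$. Since $\eps n/4>1$, inequality \eqref{eq:holder} gives
\[
\int_\ft e^{-\eps D(H)}dH\leq\int_\ft\prod_{i=1}^r\big(1+|\beta_i(H)|^2\big)^{-\eps n/4}dH<\infty .
\]
By \eqref{eq:weyl} and Theorem \ref{thm:fiber}, $\int_{|X|\leq R}e^{-a\ell(X)}dX\leq CR^\eps$. As $\ad$ is injective, $e^{\ell(X)}\geq|X|^2/C$. Summing over dyadic shells shows that $e^{-(a+\eps)\ell}$ is integrable on $\fg$.
\end{proof}

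\section{Zeta functions}\label{sec:zeta}

Let $F$ be $\C$ or a finite extension of $\Q_p$, with the normalized absolute value; thus $|z|_\C=z\bar z$. Let $\fg$ be an absolutely simple Lie algebra over $F$ with a chosen basis. Let $\mathcal H(X)$ be the largest absolute value of a minor of $\ad X$, including the empty minor, and put
\[
Z_F(a)=\int_{\fg}\mathcal H(X)^{-a}dX .
\]
Convergence does not depend on the basis. In the $p$-adic case, we give the lattice spanned by the basis measure one. For $F=\C$, the ratio of $\mathcal H$ and $e^\ell$ is bounded above and below. By Theorem \ref{thm:integral}, we can fix $s_0$ such that
\begin{equation}\label{eq:s0}
\tfrac14\leq s_0\leq\tfrac14+O(r^{-1/11}),\qquad Z_\C(1+s_0/2)<\infty .
\end{equation}

\subsection{Changing the local field}

The following lemma is a standard application of resolution of singularities; compare \cite{Den}.

\begin{lemma}\label{lem:transfer}
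Suppose that $Z_\C(a)<\infty$ for the complex Lie algebra of type $\Phi$.
\begin{enumerate}
\item $Z_F(a)<\infty$ for every $p$-adic field $F$ and every $F$-form of type $\Phi$.
\item For the split form with a Chevalley basis, $Z_{\Q_p}(a)$ is bounded independently of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $F$ for (1) and over $\Q$ for (2). The minors of $\ad X$ define a map from $\fg$ to a projective space. Choose a smooth projective compactification $Y$ of $\fg$ to which this map extends, such that $Y\smallsetminus\fg$ is a simple normal crossing divisor $\bigcup E_i$. Let $N_i$ be the largest order of a pole of a minor along $E_i$, and let $n_i$ be the order of the pole of the form $dX$. Near any point of $Y$, the measure $\mathcal H^{-a}dX$ is comparable to
\[
\prod_i|z_i|^{aN_i-n_i}\,dz,
\]
where the $z_i$ are local equations of the divisors through that point.

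Embed the base field in $\C$. Convergence of $Z_\C(a)$ implies that $aN_i-n_i>-1$ for all $i$. Since $Y(F)$ is compact, this proves (1).

For almost all $p$, the data have good reduction, and the expression above is exact on each residue disc of $Y(\Z_p)$. A disc whose reduction lies on exactly $j$ divisors then contributes at most $Cp^{j-\dim\fg}$. There are at most $Cp^{\dim\fg-j}$ such discs. Together with (1) for the remaining primes, this proves (2).
\end{proof}

\subsection{The lower bound}\label{ssec:lower}

\begin{proposition}\label{prop:lower}
If $F$ is $p$-adic, $\fg$ is split of rank $r$, and $s<\frac14-\frac1{2r}$, then $Z_F(1+s/2)=\infty$.
\end{proposition}

\begin{proof}
We may assume that $s\geq0$. Grade the natural module as $V=V_1\oplus V_0\oplus V_{-1}$. In type $A$, take $V_0=0$ and let the dimensions of $V_{\pm1}$ differ by at most one. In the other types, take $V_{\pm1}$ to be transversal maximal isotropic subspaces, and let $V_0$ be the orthogonal complement of their sum. This induces a grading $\fg=\bigoplus_{j=-2}^2\fg_j$. In types $A_r,B_r,C_r,D_r$, the ratio $\dim\fg_2/\dim\fg$ equals
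\[
\frac{\lfloor(r+1)^2/4\rfloor}{(r+1)^2-1},\qquad\frac{r-1}{4r+2},\qquad\frac{r+1}{4r+2},\qquad\frac{r-1}{4r-2},
\]
respectively. Each of these is at least $\frac14-\frac1{2r}$. We show that the integral diverges for $s<\dim\fg_2/\dim\fg$.

The spaces $\fg_{\pm2}$ consist of rectangular, symmetric, or skew-symmetric matrices. If $Y_2\in\fg_2$ has maximal rank, then $\ad Y_2$ is injective on $\fg_{-2}$. Indeed, $[z,Y_2]=0$ means that $zY_2=0$ and $Y_2z=0$. This gives $z=0$ at once, except for skew-symmetric matrices of odd size. There it shows that $z$ has rank at most one, so again $z=0$.

Use a graded Chevalley basis, and let $\fk$ be the lattice it spans. Let $\Omega\subset\fk$ be a non-empty compact open set of elements $Y=\sum Y_j$ for which $Y_2$ has maximal rank. Let $\varpi$ be a uniformizer, with $|\varpi|=1/q$, and let $\delta_k$ be the automorphism of $\fg$ that acts on $\fg_j$ by $\varpi^{-jk}$. The set $\Omega_k=\varpi^{-4k}\delta_k\Omega$ has measure at least $q^{4k\dim\fg}/C$. For $X=\varpi^{-4k}\delta_kY\in\Omega_k$,
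\[
\ad X=(\varpi^{-2k}\delta_k)\circ\ad Y\circ(\varpi^{-2k}\delta_k^{-1}).
\]
The outer factors are diagonal, with entries of absolute value at least one and determinant of absolute value $q^{2k\dim\fg}$. Hence $\mathcal H(X)\leq q^{4k\dim\fg}$.

The automorphisms $\exp(\ad z)$, for $z\in\fk\cap\fg_{-2}$, form a compact abelian group. They preserve the measure and change $\mathcal H$ by a bounded factor. The degree zero component of $\exp(\ad z)X$ is $\varpi^{-4k}Y_0+\varpi^{-6k}[z,Y_2]$. So if $\exp(\ad z)X\in\Omega_k$, then $[z,Y_2]\in\varpi^{2k}\fk$, and therefore $|z|\leq Cq^{-2k}$. It follows that $\Omega_k$ has at least $q^{2k\dim\fg_2}/C$ disjoint translates under this group. Thus
\[
Z_F(1+s/2)\geq q^{2k(\dim\fg_2-s\dim\fg)}/C,
\]
with $C$ independent of $k$. Now let $k\to\infty$.
\end{proof}

\subsection{Compact $p$-adic groups and the proofs of Theorems \ref{thm:B} and \ref{thm:local}}\label{ssec:local}

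\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $X\in\fg(\Z_p)$. By the theory of elementary divisors, the image of $\ad X$ on $\fg(\Z/p^k)$ has $\mathcal H(p^{-k}X)$ elements. So the sum in the theorem is the integral of $\mathcal H^{-a}$ over $p^{-k}\fg(\Z_p)$, and it increases to $Z_{\Q_p}(a)$. Apply \eqref{eq:s0}, Lemma \ref{lem:transfer}, and Proposition \ref{prop:lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The number $\alpha(K)$ is a commensurability invariant \cite[Lemma 2.2]{LM}. We may therefore assume that $K=\exp\fu$ as in Theorem \ref{thm:orbit}(1), where $\fu$ is a lattice over the ring of integers of $F$. The Killing form and an additive character of $F$ identify $\widehat\fu$ with $\fg/\fu^\perp$. If $\lambda$ corresponds to $X$, then $\|\lambda\|$ is the size of the image of $\ad X:\fu\to\fg/\fu^\perp$. This is $\mathcal H(X)$ up to a bounded factor. Hence $\zeta_K(s)$ converges if and only if $Z_F(1+s/2)$ does. By Lemma \ref{lem:transfer}, $\zeta_K(s_0)<\infty$. The lower bound is Proposition \ref{prop:lower}.
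\end{proof}

\subsection{Uniformity in $p$ and the proof of Theorem \ref{thm:adelic}}\label{ssec:adelic}

Let $G$ be as in Theorem \ref{thm:adelic}. We cannot pass to a congruence subgroup of $G(\Z_p)$, since its index grows with $p$. Instead we combine the orbit method with Clifford theory, following the approach of \cite{Avn,AKOV16}.

\subsubsection{Subgroups of $G(\F_p)$}

For a finite group $B$ and a $2$-cocycle $\omega$ on $B$, let $\zeta_{B,\omega}(s)$ be the sum of $(\dim\rho)^{-s}$ over the irreducible projective representations of $B$ with cocycle $\omega$. If $B'\subset B$ and $s\geq0$, Frobenius reciprocity gives
\begin{equation}\label{eq:frobenius}
\zeta_{B,\omega}(s)\leq[B:B']\,\zeta_{B',\omega}(s).
\end{equation}

\begin{lemma}\label{lem:subgroups}
Let $p$ be large and let $S\subset G(\F_p)$. With the notation of \S\S\ref{ssec:nori}, put
\[
\overline S=S/O_p(S),\qquad c=\dim G-\dim\bS,\qquad\beta=8\sqrt r+8c/\sqrt r .
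\]
Then $[S:S^+]\leq Cp^\beta$, and $\zeta_{\overline S,\omega}(1/4)\leq Cp^\beta$ for every cocycle $\omega$.
\end{lemma}

\begin{proof}
Let $h$ be the Coxeter number of $G$ and let $d$ be the dimension of its natural module. Then $r<h$, $d\leq h+2$, and $d\leq2r+1$. Let $r_1\geq r_2\geq\cdots$ and $h_1,h_2,\ldots$ be the ranks and Coxeter numbers of the simple factors of $\bL$ over $\overline{\F_p}$. If $\bL$ is trivial, put $r_1=0$.

A Borel subgroup of $\bS$ lies in a Borel subgroup of $G$. Comparing dimensions gives $rh-2c\leq\sum r_ih_i$. Each simple factor acts non-trivially on some composition factor of the natural module, and the composition factors are tensor products. A non-trivial representation of the $i$-th factor has dimension at least $h_i$, because every non-zero weight has at least $h_i$ Weyl conjugates. Hence $\sum h_i\leq d\leq h+2$. It follows that $rh-2c\leq r_1(h+2)$, and so
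\[
t:=r-r_1\leq2+2c/r .
\]
It is therefore enough to bound both quantities by $Cp^{4t\sqrt r}$.

Suppose that $t\geq\sqrt r$. An abelian subgroup of $\GL_d(\F_p)$ of order prime to $p$ spans a commutative semisimple algebra, so it has at most $p^d$ elements. The natural representation of $G$ has a kernel of order at most two. By Theorem \ref{thm:nori}(3), $[S:S^+]\leq Cp^d$. By \eqref{eq:frobenius} and Theorem \ref{thm:finite}(1), $\zeta_{\overline S,\omega}(0)\leq Cp^{d+r}$. Since $d+r\leq4r\leq4t\sqrt r$, this case is done.

Suppose that $t<\sqrt r$. The simple factor $\bL_1$ of rank $r_1$ is then unique, and hence defined over $\F_p$. Let $\overline S_1\subset S^+/O_p(S)$ be the image of $\widetilde{\bL}_1(\F_p)$. It has at least $p^{\dim\bL_1}/C$ elements.

Let $\bN$ be the reduced stabilizer of $\Lie\bS$ in $G_{\F_p}$. It contains $S$ and normalizes $\bS$. It has at most $C$ components, because the stabilizers of subspaces form a family of finite type over $\Z$. The reductive group $\bN^\circ/R_u(\bN^\circ)$ is isogenous to the product of $\bL_1$ and a reductive group of rank at most $t$. By the classification, the latter has dimension at most $4t^2$. Since $S\cap R_u(\bN^\circ)\subset O_p(S)$, we get $|\overline S|\leq Cp^{\dim\bL_1+4t^2}$. Thus
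\[
[S:S^+]\leq[\overline S:\overline S_1]\leq Cp^{4t^2}\leq Cp^{4t\sqrt r}.
\]
As $r$ is large, $h_1>8$. Theorem \ref{thm:finite}(2) gives $\zeta_{\overline S_1,\omega}(1/4)\leq C$, and \eqref{eq:frobenius} finishes the proof.
\end{proof}

\subsubsection{Clifford theory}

Let $p$ be large, $K=G(\Z_p)$, and $\fk=\fg(\Z_p)$. Note that $O_p(K)$ is the first congruence subgroup. Given $\lambda\in\widehat\fk$, put $K^0=K$ and define inductively:
\begin{itemize}
\item $U^i=O_p(K^i)$ and $\fu^i=\log U^i$;
\item $\tau^i$ is the irreducible character of $U^i$ attached to the orbit of $\lambda|_{\fu^i}$;
\item $K^{i+1}$ is the stabilizer of $\tau^i$ in $K^i$.
\end{itemize}
The $K^i$ decrease and the $U^i$ increase, so the triples $(K^i,U^i,\tau^i)$ stabilize. We call the final triple $t=(K_t,U_t,\tau_t)$ the \emph{type} of $\lambda$, and we write $\fu_t=\log U_t$.

The construction is $K$-equivariant, and it uses only $\lambda|_{\fu_t}$. So the set $\Omega_t\subset\widehat\fk$ of elements of type $t$ consists of all extensions to $\fk$ of the elements of the orbit attached to $\tau_t$. The stabilizer of $t$ in $K$ is exactly $K_t$. Indeed, an element fixing $t$ can be multiplied by an element of $U_t$ so that it fixes $\lambda|_{\fu_t}$, and then it lies in every $K^i$, by induction.

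Let $S_t$ be the image of $K_t$ in $G(\F_p)$, so that $K_t/U_t=\overline{S_t}$. Let $c_t$ and $\beta_t$ be the numbers attached to $S_t$ in Lemma \ref{lem:subgroups}.

\begin{lemma}\label{lem:group.side}
For $\frac14\leq s\leq1$, we have $\zeta_K(s)\leq C\sum_tp^{3\beta_t-c_t(1+s)}\,\tau_t(1)^{-s}$, where $t$ runs over all types.
\end{lemma}

\begin{proof}
Let $\chi^0$ be an irreducible character of $K^0=K$. Given an irreducible character $\chi^i$ of $K^i$, choose a constituent $\tau^i$ of its restriction to $U^i=O_p(K^i)$. Let $K^{i+1}$ be the stabilizer of $\tau^i$, and let $\chi^{i+1}$ be the Clifford correspondent of $\chi^i$. The restriction of $\tau^{i+1}$ to $U^i$ is a multiple of $\tau^i$. By the character formula in Theorem \ref{thm:orbit}(2), the orbit of $\tau^{i+1}$ restricts to the orbit of $\tau^i$. So the sequence is the one attached to some $\lambda\in\widehat\fk$.

We conclude that $\chi^0$ is induced from an irreducible character of $K_t$ lying over $\tau_t$, for some type $t$. Such characters correspond to the irreducible projective representations $\rho$ of $\overline{S_t}$ with a certain cocycle $\omega_t$, and they have degree $\tau_t(1)\dim\rho$. Each type has $[K:K_t]$ conjugates, which give the same induced characters. Therefore
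\[
\zeta_K(s)\leq\sum_t[K:K_t]^{-1-s}\,\tau_t(1)^{-s}\,\zeta_{\overline{S_t},\omega_t}(s).
\]
By Lemma \ref{lem:subgroups}, $[K:K_t]\geq p^{c_t-\beta_t}/C$ and $\zeta_{\overline{S_t},\omega_t}(s)\leq Cp^{\beta_t}$.
\end{proof}

\begin{lemma}\label{lem:Lie.side}
For every type $t$ and every $s\geq0$,
\[
\sum_{\lambda\in\Omega_t}\|\lambda\|^{-1-s/2}\geq p^{-c_t(1+s)}\,\tau_t(1)^{-s}.
\]
\end{lemma}

\begin{proof}
We drop the index $t$ from $U,\fu,\tau,S,c$. Let $\fh\subset\fk$ be the preimage of $\Lie\bS$. It has index $p^c$, it contains $\fu$ as an ideal, and $\fh/\fu=\Lie\bL$. Fix $\mu\in\widehat\fu$ in the orbit attached to $\tau$, and consider the Lie subring
\[
\fe=\{x\in\fh\mid\mu([x,\fu])=1\}.
\]

We claim that $\fe+\fu=\fh$. Every unipotent element of $S$ has a lift in $K_t$, and this lift preserves the orbit of $\mu$. Multiplying it by an element of $U$, we obtain an element $\gamma$ that fixes $\mu$ and is still unipotent modulo $p$. By the Campbell--Hausdorff formula, this multiplication does not change the logarithm modulo $\fu$. Since $p$ is large, the series for $\log\Ad\gamma$ shows that $\ad(\log\gamma)\in(\Ad\gamma-1)\End(\fu)$. Hence $\log\gamma\in\fe$. The claim now follows from Theorem \ref{thm:nori}(2). In particular, $[\fh:\fe]=[\fu:\rad\mu]=\tau(1)^2$.

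Let $\mu'$ be any extension of $\mu$ to $\fh$. The form $\mu'([x,y])$ on $\fe$ descends to a $2$-cocycle on $\fe/(\fe\cap\fu)=\Lie\bL$, with values in the $p$-th roots of unity. The Killing form of $\Lie\bL$ is non-degenerate, so this cocycle is a coboundary. After multiplying $\mu'$ by a character of $\fh/\fu$, we may assume that $\mu'([\fe,\fe])=1$, and hence that $\mu'([\fe,\fh])=1$.

Let $\lambda$ be one of the $p^c$ extensions of $\mu'$ to $\fk$. The map $x\mapsto\lambda([x,\cdot\,])$ sends $\fe$ to the dual of $\fk/\fh$, and its kernel lies in $\rad\lambda$. Thus $\|\lambda\|\leq p^c[\fk:\fe]=p^{2c}\tau(1)^2$. Letting $\mu$ vary in its orbit, we get $p^c\tau(1)^2$ elements of $\Omega_t$ that satisfy this bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adelic}]
We saw in \S\S\ref{ssec:local} that $\alpha(G(\Z_p))\leq s_0$ for each $p$, so it is enough to treat large $p$. Then the Killing form is unimodular on $\fk$, and $\sum_{\lambda\in\widehat\fk}\|\lambda\|^{-a}=Z_{\Q_p}(a)$. Put $s_1=s_0+24/\sqrt r$, which is at most $1$ for large $r$. We have
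\[
3\beta_t-c_t(1+s_1)=24\sqrt r-c_t(1+s_0).
\]
The sets $\Omega_t$ are disjoint. By Lemmas \ref{lem:group.side}, \ref{lem:Lie.side}, and \ref{lem:transfer},
\[
\zeta_K(s_1)\leq Cp^{24\sqrt r}\,Z_{\Q_p}(1+s_0/2)\leq Cp^{24\sqrt r}.
\]

Every non-trivial irreducible representation of $K$ has dimension at least $(p^r-1)/2$. If it factors through $G(\F_p)$, this is Theorem \ref{thm:finite}(3). Otherwise, restrict it to the last principal congruence subgroup that acts non-trivially. The restriction contains a $G(\F_p)$-orbit of non-trivial characters of $\fg(\F_p)$. This orbit is not a single point, so the same bound applies to its permutation representation.

Consequently, for $s\geq s_1+26/\sqrt r$,
\[
\zeta_K(s)-1\leq Cp^{-26\sqrt r}\,\zeta_K(s_1)\leq Cp^{-2}.
\]
By \eqref{eq:s0}, $s_1+26/\sqrt r=\frac14+O(r^{-1/11})$.
\end{proof}

\subsection{Arithmetic lattices and the proof of Theorem \ref{thm:A}}\label{ssec:arith}

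\begin{theorem}[{\cite[Theorems 1.1 and 1.4]{AKOV16}}]\label{thm:AKOV}
If $G(O_{k,T})$ is an arithmetic lattice with the congruence subgroup property, then $\alpha(G(O_{k,T}))$ depends only on the absolute root system of $G$. If $G$ is defined over the ring of integers $O_k$, this number equals $\alpha(G(\widehat{O_k}))$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $G$ be the simply connected Chevalley group scheme with the same absolute root system as $\Gamma$. The group $G(\Z)$ has the congruence subgroup property \cite{Mat}. By Theorem \ref{thm:AKOV} and commensurability invariance, $\alpha(\Gamma)$ is the abscissa of convergence of
\[
\zeta_{G(\widehat\Z)}(s)=\prod_p\zeta_{G(\Z_p)}(s).
\]
By Theorem \ref{thm:adelic}, the product converges for $s\geq\frac14+Ar^{-1/11}$. By Theorem \ref{thm:local}, each of its factors diverges for $s<\frac14-\frac1{2r}$.
\end{proof}

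\end{document}
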